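\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{prob}{Problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\sJ}{{\mathsf J}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ch}{\mathrm{Ch}}
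\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title{Uniform Chow stability of extremal K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polarized manifold $(X,L)$ with an extremal K\"ahler metric is Chow polystable relative to a maximal torus in its embedding by $L^k$ for every $k\ge k_0$, where $k_0$ depends only on the Hilbert polynomial. Conversely, a quantitative form of this stability for a single $k\ge k_0$ implies that an extremal metric exists. The main step, carried out by reduction to positive characteristic, is that the Chow stability thresholds converge to the K-stability threshold uniformly in families. It is combined with recent work of S.~Boucksom--M.~Jonsson~\cite{BJ3} and A.~Trusiani~\cite{Tr}. The result is a uniform version, with a converse, of a theorem of S.~K.~Donaldson~\cite{Do1} and of its extension conjectured by V.~Apostolov and H.~Huang~\cite{AH}.
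\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a connected complex projective manifold of dimension $n\ge1$, polarized by an ample line bundle $L$. Following E.~Calabi~\cite{Ca}, a K\"ahler metric in $2\pi c_1(L)$ is {\it extremal} if the gradient of its scalar curvature is a real holomorphic vector field. Metrics of constant scalar curvature (CSC) are the basic examples. We write $\Aut_0(X,L)$ for the identity component of the group of automorphisms of $X$ which lift to $L$.

S.~K.~Donaldson~\cite{Do1} showed that if $\Aut_0(X,L)$ is trivial and a CSC metric exists, then $(X,L^k)$ is Chow stable for $k\gg1$. In the presence of automorphisms even semistability can fail~\cite{OSY}. In their study of extremal metrics on products, V.~Apostolov and H.~Huang~\cite[Conjecture~1]{AH} proposed the general statement: an extremal metric should make $(X,L^k)$ Chow polystable {\it relative to a maximal torus} $T\subset\Aut_0(X,L)$ for $k\gg1$. This was proved by T.~Mabuchi~\cite{Ma} and R.~Seyyedali~\cite{Se}; see also \cite{ST,Has}. In all of these results, the exponent from which stability holds depends on the manifold. They therefore do not place the extremal manifolds of a given numerical type inside any one problem of geometric invariant theory, and one is led to the following question.

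\begin{prob}\label{problem}
Can the exponent be bounded in terms of the Hilbert polynomial of $(X,L)$? Does the Chow point of one such embedding decide whether an extremal metric exists?
\end{prob}

We comment on what is known.

\smallskip
To begin with, the proofs just quoted perturb the extremal metric to a balanced one. The exponent they need depends on curvature and spectral bounds, which are lost when $X$ degenerates. Noetherian induction does not help, as the stable loci for different $k$ are not known to be nested. Nor can one argue on a compactified moduli space, whose boundary points may be asymptotically unstable~\cite{WX}. Uniform exponents have been found by direct methods for special classes, notably for curves~\cite{Mu}, for canonically polarized surfaces~\cite{Gi} and, recently, for K3 surfaces~\cite{LiZ}.

\smallskip
Next, the existence problem now has an algebraic answer. K-polystability is not sufficient~\cite{Liu}, but uniform relative K-stability is necessary and sufficient, by work of S.~Boucksom--M.~Jonsson~\cite{BJ3} and A.~Trusiani~\cite{Tr} which builds on \cite{CC,LiC}; see also \cite{DZ}. This condition involves all exponents at once. It describes the limit of the Chow weights of each fixed test configuration, and gives no direct bound when the test configuration varies with $k$. To deduce asymptotic Chow stability, T.~Mabuchi and Y.~Nitta~\cite{MN} built such sequences into their definition of K-stability.

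\smallskip
Finally, a positive answer forces the extremal members of an algebraic family to form a constructible set. For manifolds with finite automorphism group, Zariski openness of the CSC locus is known for K\"ahler--Einstein Fano manifolds and under geometric bounds \cite{Do2,Od,ZZ}, and R.~Dervan~\cite{De} proved in general that this locus is a countable intersection of Zariski open sets.

\smallskip
To state our answer, we measure the stability of the $k$-th Chow point by
$$\sigma_k(X,L)=\inf_w \frac{2\,\Ch_T(w)}{\|w\|_T}.$$
Here $w$ runs over the one-parameter subgroups of ${\rm GL}(H^0(X,L^k))$ commuting with $T$, $\Ch_T(w)$ is the normalized Hilbert--Mumford weight of the component of $w$ orthogonal to $T$, and $\|w\|_T$ is the size of that component (see Definition~\ref{d:sigma}).

\begin{thm}\label{main}
For every polynomial $P$ there are an integer $k_0$ and a number $\varepsilon>0$ with the following property. If $(X,L)$ is a polarized manifold with Hilbert polynomial $P$, and $T\subset \Aut_0(X,L)$ is a maximal torus, then the following are equivalent.
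\begin{enumerate}
\item[\rm (i)] The class $2\pi c_1(L)$ contains an extremal K\"ahler metric.
\item[\rm (ii)] $\sigma_k(X,L)\ge\varepsilon$ for every $k\ge k_0$.
\item[\rm (iii)] $\sigma_k(X,L)\ge\varepsilon$ for some $k\ge k_0$.
\end{enumerate}
In particular, {\rm (i)} implies that for every $k\ge k_0$ the pair $(X,L^k)$ is Chow polystable relative to $T$, and is Chow stable if $\Aut_0(X,L)$ is trivial.
\end{thm}

By \cite[Theorem~4]{AH}, relative balanced metrics then exist on $L^k$ for all $k\ge k_0$. We derive Theorem~\ref{main} from a statement about all polarized manifolds, stable or not. Let $\sigma(X,L)$ be the threshold of uniform K-stability relative to $T$, recalled in \eqref{e:sigma}.

\begin{thm}\label{uniform}
As $k\to\infty$, $\sigma_k(X,L)$ converges to $\sigma(X,L)$, uniformly over all polarized manifolds with a given Hilbert polynomial.
\end{thm}

\begin{cor}\label{locus}
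In an algebraic family of polarized manifolds, the fibres admitting an extremal metric form a Zariski constructible subset of the base. This subset is open if a torus acts on the polarized family, fibre by fibre, as a maximal torus of each fibre.
\end{cor}

The plan of the proof is as follows. The inequality $\limsup\sigma_k\le\sigma$ is Riemann--Roch; the difficulty is to bound Chow weights from below. After a review in Section~\ref{s:review}, we prove in Section~\ref{s:frobenius} that the first two terms of the Riemann--Roch formula on a manifold $Y$ bound the number of sections of a large divisor on {\it any} blow-up of $Y$, with an error independent of the blow-up (Proposition~\ref{twoterm}). The term $K_Y/2$ arises as the limiting slope of the Frobenius push-forward of $\cO_Y$. In Section~\ref{s:weight} we obtain two lower bounds for the Chow weight. The first involves the whole non-Archimedean entropy, with a poor constant. The second has the sharp constant, but sees only the part of the entropy carried by a fixed model. The first bound makes a sequence of nearly optimal one-parameter subgroups converge, over a larger field, to a potential of finite energy, and the second bounds the K-energy of this limit. This is done in Section~\ref{s:proof}.

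Several ideas are borrowed. The comparison of ordinary and Frobenius powers of an ideal is modelled on the Hilbert--Kunz approach to Lech's inequality~\cite{Han}; the link between that inequality and Chow stability is due to D.~Mumford~\cite{Mu} (see also \cite{MS}). Frobenius push-forwards are used for other numerical inequalities in \cite{Sun,DH}. The approximation by multiplier ideals goes back to J.-P.~Demailly and is used here as in \cite{BBJ}. Limits of ideals over an ultrapower were introduced in birational geometry in \cite{dFM}, and a related construction enters K-stability in \cite{BlJ}.

\section{Relative Chow stability and the non-Archimedean K-energy}\label{s:review}
We collect here the notation and the known results to be used. Line bundles are written additively, and pull-backs are omitted. Put $V=L^n$ and $\bar S=-nK_X\cdot L^{n-1}/V$, so that
\begin{equation}\label{e:RR}
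N:=h^0(X,kL)=\frac{k^nV}{n!}\Big(1+\frac{\bar S}{2k}+O(k^{-2})\Big).
\end{equation}
Fix a complex torus $T\subset \Aut_0(X,L)$ with a lift to $L$, and take $k$ large.

A {\it weighted basis} $w$ of level $k$ is a basis $s_1,\dots,s_N$ of $H^0(X,kL)$ made of $T$-eigenvectors, with characters $\alpha_j$, together with real numbers $w_j$. We write $\bar w$ for the mean of the $w_j$. The Chow form of $X$ is a polynomial of degree $(n+1)k^nV$ in the coefficients $u_{ij}$ of $n+1$ sections $\sum_j u_{ij}s_j$. Give $u_{ij}$ the weight $w_j$, let $e(w)$ be the least weight of a monomial of the Chow form, and set
$$\Ch(w)=\bar w-\frac{e(w)}{(n+1)k^nV}.$$
This depends only on the filtration by the spaces $W_\nu={\rm span}\{s_j: w_j\le \nu\}$. Since the Chow form is a $T$-eigenvector, for every real cocharacter $\xi$ of $T$ and $c\in\R$ we have
$$\Ch(w+\langle\alpha,\xi\rangle+c)=\Ch(w)+\tfrac12\Fut_k(\xi),$$
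where $\Fut_k$ is linear. By equivariant Riemann--Roch, $\Fut_k$ converges to the Futaki invariant $\Fut$. Decompose $w=w^\perp+\langle\alpha,\xi(w)\rangle+c$, with $w^\perp\in\R^N$ orthogonal to all affine functions of the characters. The covariance matrix of the $\alpha_j/k$ converges to a positive definite matrix, so the linear map $\xi(\cdot)$ satisfies
\begin{equation}\label{e:xi}
|\xi(w)|\le \frac{C}{kN}\sum_j|w_j|.
\end{equation}

\begin{defn}\label{d:sigma}
We put $\Ch_T(w)=\Ch(w^\perp)=\Ch(w)-\frac12\Fut_k(\xi(w))$,
$$\|w\|_T=\frac1k\min_\xi\Big(\overline{w+\langle\alpha,\xi\rangle}-\min_j(w_j+\langle\alpha_j,\xi\rangle)\Big),\qquad
\sigma_k=\inf_{w^\perp\neq0}\frac{2\,\Ch_T(w)}{\|w\|_T}.$$
\end{defn}

The integral vectors $w^\perp$ are the one-parameter subgroups of the group $G^c_{T^\perp}$ of \cite[Section~2]{AH}. By the Hilbert--Mumford criterion, $\sigma_k>0$ implies that the Chow form has closed orbit and finite stabilizer under this group. In particular $(X,kL)$ is then Chow polystable relative to $T$.

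\smallskip
As in \cite{BHJ,BJ1}, we identify normal semiample test configurations, up to pull-back, with functions $\varphi$ on the Berkovich analytification of $X$ for the trivial absolute value. They form a set $\cH$, and $\cH^T$ denotes the $T$-invariant ones. Each $\varphi$ is represented by a relatively semiample $\Q$-divisor $\cL_\varphi$ on a normal projective variety $\cX$, with a morphism $\cX\to X\times\PP^1$ which is an isomorphism away from $t=0$. The divisor $\cL_\varphi-L$ is {\it vertical}, i.e. supported in the central fibre $\cX_0$, and $\varphi\le\psi$ if and only if $\cL_\psi-\cL_\varphi$ is effective. We use the functionals
$$\sE(\varphi)=\frac{\cL_\varphi^{n+1}}{(n+1)V},\qquad \sJ(\varphi)=\sup\varphi-\sE(\varphi),\qquad \Ent(\varphi)=\int A_X\,\MA(\varphi),$$
$$\sM(\varphi)=\Ent(\varphi)+V^{-1}K_X\cdot\cL_\varphi^n+\bar S\,\sE(\varphi),$$
where $A_X\ge0$ is the log discrepancy and $\MA(\varphi)$ the Monge--Amp\`ere probability measure. They are homogeneous under the normalized base change $t\mapsto t^d$, which makes $\cX_0$ reduced for divisible $d$. When $\cX_0$ is reduced, $\Ent(\varphi)=V^{-1}K_{\cX/X\times\PP^1}\cdot\cL_\varphi^n$. Moreover $\sE$ is increasing, and
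\begin{equation}\label{e:standard}
\sE(\psi)-\sE(\varphi)\le\int(\psi-\varphi)\MA(\varphi),\qquad \int(\sup\varphi-\varphi)\MA(\varphi)\le(n+1)\sJ(\varphi).
\end{equation}

A weighted basis with rational weights defines $\varphi_w=k^{-1}\max_j(\log|s_j|-w_j)$ in $\cH^T$, and Mumford's formula \cite[Proposition~2.11]{Mu} reads
\begin{equation}\label{e:mumford}
\Ch(w)=\bar w+k\,\sE(\varphi_w).
\end{equation}
Conversely, $\psi\in\cH^T$ defines at each level a filtration $w^\psi$, in which $s$ has weight $\sup(\log|s|-k\psi)$. Clearly $\varphi_{w^\psi}\le\psi$. If $\varphi_w\le\psi$, then $w^\psi_j\le w_j$ in an eigenbasis adapted to both filtrations. As $k\to\infty$,
\begin{equation}\label{e:limits}
2\big(\overline{w^\psi}+k\,\sE(\psi)\big)\to\sM(\psi),\qquad \xi(w^\psi)\to\xi(\psi),\qquad\|w^\psi\|_T\to\sJ_T(\psi).
\end{equation}
For the first limit, make a base change after which the ample model of $\psi$ has reduced central fibre and $\cL_\psi$ is an integral Weil divisor, and apply the two-term Riemann--Roch formula on a normal variety as in \cite{BHJ}. The other two follow from the convergence of the distributions of $(\alpha_j/k,w^\psi_j/k)$, and of the minimal weights of each twist. Here $\xi(\psi)$ is the orthogonal projection of $\psi$ to the real cocharacters, and $\sJ_T(\psi)$ is the infimum of $\sJ$ over the twists of $\psi$ by them. The relative K-energy of G.~Sz\'ekelyhidi~\cite{Sz} is $\sM_T(\psi)=\sM(\psi)-\Fut(\xi(\psi))$, and we put
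\begin{equation}\label{e:sigma}
\sigma=\inf\{\sM_T(\psi)/\sJ_T(\psi)\ :\ \psi\in\cH^T,\ \sJ_T(\psi)>0\}.
\end{equation}
This is a real number, as $\sM_T$ is invariant under twisting and $\sM_T\ge-C\sJ$. For maximal $T$, the numbers $\sigma_k$ and $\sigma$ depend only on $(X,L)$.

By a {\it model} we mean a smooth projective test configuration $\cY$ over $\PP^1$ which dominates $X\times\PP^1$ and whose central fibre has simple normal crossing support. Set
$$\kappa_\cY(\varphi)=V^{-1}K_{\cY/\PP^1}\cdot\cL_\varphi^n.$$
The space $\cE^1$ of potentials of finite energy is the completion of $\cH$ for a metric $d_1$ such that $d_1(\varphi,\psi)=\sE(\psi)-\sE(\varphi)$ when $\varphi\le\psi$. The functionals $\sE$, $\sJ$, $\kappa_\cY$ extend continuously to $\cE^1$, and $\xi$, $\sJ_T$ to its $T$-invariant part $\cE^{1,T}$. On $\cE^1$, the entropy is the supremum over all models of the continuous extensions of $V^{-1}(K_{\cY/X\times\PP^1}+\cY_{0,\rm red}-\cY_0)\cdot\cL_\varphi^n$. For these facts see \cite{BJ1,BJ2,BJ3}. Since $\cY_0-\cY_{0,\rm red}$ is effective,
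\begin{equation}\label{e:sup}
\sM(\varphi)\le\sup_\cY\kappa_\cY(\varphi)+\bar S\,\sE(\varphi)\qquad\text{for }\varphi\in\cE^1.
\end{equation}

We shall use the following results from the preprint \cite[Corollary~A and Theorem~C]{Tr}; compare \cite[Theorem~B]{BJ3}.

\begin{thm}\label{ytd}
{\rm (a)} Every $\varphi\in\cE^{1,T}$ is the $d_1$-limit of a sequence $\psi_j\in\cH^T$ with $\Ent(\psi_j)\to\Ent(\varphi)$. Hence $\sM_T(\varphi)\ge\sigma\sJ_T(\varphi)$ whenever $\sJ_T(\varphi)>0$.

{\rm (b)} If $T$ is maximal, then $2\pi c_1(L)$ contains an extremal metric if and only if $\sigma>0$.
\end{thm}

\section{Counting sections with the Frobenius morphism}\label{s:frobenius}
A {\it family} will be a smooth projective morphism with connected fibres over a complex variety, with a relatively ample line bundle. Our manifolds vary in fixed families. The letter $C$ denotes constants which depend only on these families and on the parameters indicated, and $k$ is assumed larger than such a constant.

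Finitely many varieties, sheaves and maps over $\C$ are defined over a finitely generated subring. A {\it general reduction} is the geometric fibre over a general closed point of its spectrum. It preserves smoothness, irreducibility, ampleness, global generation, intersection numbers and the ranks of given linear maps. In characteristic $p$, we let $q$ be a power of $p$ tending to infinity and $\Fr$ the $q$-th power Frobenius morphism. For an ideal $\fa$, the ideal generated by the $q$-th powers of its elements is $\fa^{[q]}$.

On a smooth projective $Y$ of dimension $d$, the sheaf $\Fr_*\cO$ is locally free of rank $q^d$, with dual $\Fr_*\cO((1-q)K_Y)$. Combining this with the formula $c_1(\Fr_*\cO(B))\equiv c_1(\Fr_*\cO)+q^{d-1}B$ gives
\begin{equation}\label{e:c1}
c_1(\Fr_*\cO)\equiv\tfrac12(q^d-q^{d-1})K_Y.
\end{equation}

Let now $Y$ be a complex projective manifold of dimension $d$, let $H$ be very ample, and put $a=d+1$. Choose $x_0,\dots,x_d\in H^0(Y,H)$ whose Jacobian determinant, a section of $K_Y+aH$, is non-zero. Let $R$ be its divisor and $G=R+a\,{\rm div}(x_0)$. For a general choice, $G$ avoids any given point.

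If $W\neq 0$ is a space of sections of a line bundle on $Y$, its {\it moving part} $P_W$ is a globally generated divisor on a blow-up of $Y$. For an effective divisor $Z$ on $Y$, we write $W|_Z$ for the quotient of $W$ by the sections vanishing on $Z$.

\begin{lemma}\label{exact}
For every such $W$ there are real numbers $c_Z\ge0$, indexed by the divisors $0<Z\le G$, such that $\sum c_ZZ\equiv aH+\frac12K_Y$ and
$$\dim W+\sum_Z c_Z\dim W|_Z\le\frac{(P_W+aH)^d}{d!}.$$
\end{lemma}

\begin{proof}
We may pass to a general reduction, since a numerical equivalence which holds there holds over $\C$. For large $q$ the bundle $\cF=\Fr_*\cO(qaH)$ is $0$-regular with respect to $H$, hence globally generated. Put $y_i=x_i/x_0$. The form $dy=dy_1\wedge\dots\wedge dy_d$ is non-zero, with divisor $R-a\,{\rm div}(x_0)$. Thus the $r=q^d$ sections $x_0^{qa}y^\beta$, $0\le\beta_i<q$, are a basis of $\cF$ at the generic point.

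The quotient of $\cF$ by the subsheaf they generate is killed by $\cO(-G)$. Indeed, write a local section as $f=x_0^{qa}\sum f_\beta^qy^\beta$. The iterated Cartier operator sends $fx_0^{-qa}y^{(q-1,\dots,q-1)-\beta}dy$ to $f_\beta\, dy$. The poles of the former are bounded by $2qa\,{\rm div}(x_0)$, so those of the latter are bounded by $2a\,{\rm div}(x_0)$. This says that $f_\beta\in\cO(G)$.

Extend these $r$ sections to a sequence $g_1,g_2,\dots$ of global generators of $\cF$. Let $\cF_i$ be generated by the first $i$, and write $\cF_i/\cF_{i-1}\cong\cO/\fb_i$. Then $\fb_i=0$ for $i\le r$. For $i>r$ we have $\fb_i\supset\cO(-G)$, so the divisorial part $Z_i$ of $\fb_i$ satisfies $0\le Z_i\le G$. Moreover $\sum_{i>r}Z_i$ represents $c_1(\cF)$.

Let $U_i$ be the span of the sections $s^qg_j$, with $s\in W$ and $j\le i$. If $s^qg_i\in U_{i-1}$, then $s$ vanishes modulo $\fb_i$. Hence $\dim U_i/U_{i-1}$ is at least $\dim W$ for $i\le r$, and at least $\dim W|_{Z_i}$ for $i>r$. All the $U_i$ lie in $H^0(q(P_W+aH))$, so that
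$$q^d\dim W+\sum_{i>r}\dim W|_{Z_i}\le \frac{q^d(P_W+aH)^d}{d!}+o(q^d).$$
For $Z>0$ the numbers $q^{-d}\#\{i:Z_i=Z\}$ are bounded, by \eqref{e:c1}. Their limits along a subsequence are the required $c_Z$.
\end{proof}

Let $Y'\to Y$ be birational, with $Y'$ normal and projective, and let $D$ be a big Cartier divisor on $Y'$. The function $\vol^{1/d}$ is concave and homogeneous on the big cone \cite[Section~11.4]{Laz}. There is therefore a linear form $\gamma$ on $N^1(Y')_\R$ with
\begin{equation}\label{e:support}
\gamma(D)=\vol(D),\qquad \vol(D')^{1/d}\,\vol(D)^{1-1/d}\le\gamma(D')\quad\text{for all big }D'.
\end{equation}
It is non-negative on effective classes. (By \cite{BFJ}, $\gamma$ is the positive intersection product $\langle D^{d-1}\rangle$, but only \eqref{e:support} will be used.)

\begin{prop}\label{twoterm}
Let $(Y,H)$ vary in a family, and fix $\Lambda>0$. If $\vol(D)\ge k^d/\Lambda$ and $\gamma(H)\le\Lambda k^{d-1}$, then
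$$h^0(Y',D)\le\frac{\vol(D)}{d!}-\frac{\gamma(K_Y)}{2(d-1)!}+Ck^{d-3/2},$$
where $C$ depends on the family and on $\Lambda$, but not on $Y'$ or $D$.
\end{prop}

\begin{proof}
Put $v=\vol(D)/d!$ and $\gamma'=\gamma/(d-1)!$, and regard $W=H^0(Y',D)$ as a space of sections of the push-forward of $D$ to $Y$. The numbers $|\gamma(K_Y)|$ and $\gamma(Z)$, for $0<Z\le G$, are at most $Ck^{d-1}$. We may thus assume that $\dim W\ge v-Ck^{d-1}$. By \eqref{e:support}, if $1\le j\le2\sqrt k$ and $|\gamma(B)|\le Cjk^{d-1}$, then
\begin{equation}\label{e:taylor}
\vol(D+B)/d!\le v+\gamma'(B)+Cj^2k^{d-2}.
\end{equation}

Choose $x_0,\dots,x_d$ generic over a countable algebraically closed field $K$ over which $Y$, $H$, $Y'$ and $D$ are defined. Fix $0<Z\le G$ and $j=\lceil\sqrt k\rceil$. Let $Z_1,\dots,Z_j$ be the images of $Z$ under automorphisms of $\C/K$ which carry $(x_0,\dots,x_d)$ to independent generic tuples. Then $Z_i\equiv Z$ and $\dim W|_{Z_i}=\dim W|_Z$. No two of the $Z_i$ share a component, and none contains the image of an exceptional divisor of $Y'\to Y$. An element of $W$ vanishing on every $Z_i$ is therefore a section of $D-\sum Z_i$ on $Y'$. Apply Lemma~\ref{exact} to the space of these elements, discarding the terms $c_Z$. With \eqref{e:taylor} we get
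$$\dim W-j\dim W|_Z\le\vol(D-jZ+aH)/d!\le v-j\gamma'(Z)+Ck^{d-1}.$$
Hence $\dim W|_Z\ge\gamma'(Z)-Ck^{d-3/2}$. Now apply Lemma~\ref{exact} to $W$ itself. Intersecting with $H^{d-1}$ shows that $\sum c_Z\le C$, so
$$\dim W+\gamma'(aH+\tfrac12K_Y)-Ck^{d-3/2}\le\vol(D+aH)/d!\le v+\gamma'(aH)+Ck^{d-2}.\qedhere$$
\end{proof}

We also need a rougher estimate, whose error is proportional to the codimension of the linear system. Let $(X,L)$ vary in a family, and put $A=kL$. Fix $h$ such that, on all fibres, $H=hL$ is very ample and $H-K_X$ is ample, and let $m_0=(n+1)h$. For $j\ge m_0$ the bundle $jL$ is $0$-regular with respect to $H$, on $X$ and on its general reductions. For an ideal $\fa$ and a vector bundle $\cF$, put
$$c(\fa;\cF)=\dim H^0(\cF)/H^0(\fa\cF).$$

\begin{lemma}\label{colength}
{\rm (a)} If $B$ is a line bundle and $\cF^\vee\otimes B$ is globally generated, then $c(\fa;\cF)\le{\rm rk}(\cF)\,c(\fa;B)$.

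{\rm (b)} On a general reduction, $c(\fa^{[q]};qA)\le q^n(1+C/k)\,c(\fa;A)$ for large $q$.

{\rm (c)} Over $\C$, every subspace $0\ne W\subset H^0(X,A)$ satisfies
$$A^n-P_W^n\le n!\,(1+C/k)\,{\rm codim}\,W.$$
\end{lemma}

\begin{proof}
(a) A general map $\cF\to B^{\oplus{\rm rk}\,\cF}$ is an isomorphism at the associated points of $\cO/\fa$. It is therefore injective modulo $\fa$.

(b) For $\cF=\Fr_*\cO(qA)$ we have $c(\fa^{[q]};qA)=c(\fa;\cF)$. With $B=A+(n+1)H$, the bundle $\cF^\vee\otimes B=\Fr_*\cO\big(K_X+q((n+1)H-K_X)\big)$ is $0$-regular for large $q$. By (a), it remains to see that $c(\fa;B)\le(1+C/k)c(\fa;A)$.

Write $A=k_1L+j_1H$ with $m_0\le k_1<m_0+h$. The numbers $c_j=c(\fa;k_1L+jH)$ form the Hilbert function of a graded module generated in degree zero over a polynomial ring in $r=h^0(H)$ variables. Any such function satisfies Macaulay's inequality $(j+1)c_{j+1}\le(j+r)c_j$. To check it, pass to an initial monomial module, and count each surviving monomial $x^\beta$ of degree $j+1$ with multiplicity $\beta_i$ over its divisor $x^\beta/x_i$. Applying the inequality $n+1$ times, starting from $j_1\ge k/C$, proves (b).

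(c) Apply (b) to the base ideal $\fa$ of $W$, and use $h^0(qP_W)\ge h^0(\fa^{[q]}(qA))$ and $c(\fa;A)\le{\rm codim}\,W$.
\end{proof}

\section{The Chow weight $\Ch$}\label{s:weight}
In this section $(X,L)$ varies in a family, and $w$ is a weighted basis of level $k$ with {\it integer weights and $\min_j w_j=0$}. We put $\varphi=\varphi_w$, $\cL=\cL_\varphi$ and $\sJ=\sJ(\varphi)=-\sE(\varphi)$, so that $\Ch(w)=\bar w-k\sJ$. Let $\fa_\nu$ be the base ideal of $W_\nu$, and $g(\nu)={\rm codim}\,W_\nu$. Then
$$c(\fa_\nu;A)\le g(\nu),\qquad\sum_{\nu\ge0}g(\nu)=N\bar w.$$
Consider the ideal $I=\sum\fa_\nu t^\nu$ on $X\times\PP^1$, cosupported in $t=0$. On any $\cX$ dominating its blow-up, it defines the effective Cartier divisor $A-k\cL$. Let $F$ be the class of a fibre over $\PP^1$, and $D_b=k\cL+bF$. The sections of $qD_b$ are the polynomials in $t$ of degree at most $qb$, with coefficients in $H^0(X,qA)$, which lie in the integral closure of $I^q$. The divisor $D_b$ is globally generated for $b\ge\max w_j$, and
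\begin{equation}\label{e:top}
D_b^{n+1}=(n+1)k^nV(b-k\sJ).
\end{equation}

Our first bound says that the Chow weight controls the entropy.

\begin{prop}\label{entropy}
With $c_n=2^{-n-1}/(n+1)$, we have $\Ch(w)\ge c_n\Ent(\varphi)-C\bar w/k$.
\end{prop}

\begin{proof}
The inequality is homogeneous in $w$. We may thus assume that the normalized blow-up $\mu:\cX\to X\times\PP^1$ of $I$ has reduced central fibre. Put $\eta=k^nV\Ent(\varphi)$, and fix $b>\max w_j$ so large that $D=D_b$ satisfies $D^{n+1}>\eta k^nV$.

The morphism defined by $|D|$ is birational onto its image. By Bertini's theorem, $n$ general members of $|D|$ cut out a smooth irreducible curve $\Gamma$, which lies in the smooth locus of $\cX$ and is transverse to $\cX_0$. Its conormal bundle is $\cN=\cO_\Gamma(-D)^{\oplus n}$. Since $t$ is a local coordinate on $\Gamma$ at the points of $\cX_0$, the map $\mu^*\Omega_{X\times\PP^1}|_\Gamma\to\Omega_\Gamma$ is onto. Its kernel $\cN'$ is a subsheaf of $\cN$. The quotient $\cN/\cN'$ is the cokernel of $\mu^*\Omega_{X\times\PP^1}|_\Gamma\to\Omega_\cX|_\Gamma$. It is supported at $t=0$, and has length $K_{\cX/X\times\PP^1}\cdot\Gamma=\eta$.

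Pass to a general reduction, and let $U\subset H^0(\cX,qD)$ consist of the polynomials lying in $I^{[q]}=\sum\fa_\nu^{[q]}t^{q\nu}$. By Lemma~\ref{colength}(b),
\begin{equation}\label{e:lowerU}
\dim U\ge q^{n+1}\Big(\frac{bk^nV}{n!}-(1+C/k)N\bar w\Big)-o(q^{n+1}).
\end{equation}
Filter $U$ by the order of vanishing $j$ along $\Gamma$. The leading terms lie in
$$H^0({\rm Sym}^j\cN(qD))=H^0(\Gamma,(q-j)D)^{\oplus\binom{j+n-1}{n-1}},$$
which is zero for $j>q$.

We claim that for $j<q$ they lie in $H^0({\rm Sym}^j\cN'(qD))$. Let $x\in\Gamma\cap\cX_0$. Choose \'etale coordinates $z$ near $\mu(x)$, and local generators $u_i$ of $I$ such that $u_1$ generates $I\cO_\cX$ at $x$. Locally, an element of $U$ is $f=\sum f_iu_i^q$ with $f_i$ regular at $\mu(x)$. The Hasse derivatives $\partial_z^{[\beta]}$ of order less than $q$ are linear over $q$-th powers. So, at a general point of $\Gamma$, the leading term of $f/u_1^q$ is
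$$\sum_i(u_i/u_1)^q\sum_{|\beta|=j}(\partial_z^{[\beta]}f_i)\,dz^\beta.$$
This is regular at $x$ as a section of ${\rm Sym}^j\mu^*\Omega_{X\times\PP^1}|_\Gamma$. It lies generically, and hence everywhere, in the subbundle ${\rm Sym}^j\cN'$. The claim follows.

The sheaf ${\rm Sym}^j\cN/{\rm Sym}^j\cN'$ has length $\binom{j+n-1}{n}\eta$ and is killed by $t^{j\eta}$. For $j\le q/2$ and large $q$ we have $H^1(\Gamma,(q-j)D-j\eta F)=0$, by the choice of $b$. Hence $H^0({\rm Sym}^j\cN(qD))$ maps onto this quotient. Using $h^0(\Gamma,(q-j)D)\le(q-j)D^{n+1}+1$, we obtain
\begin{align*}
\dim U&\le\sum_{j\le q}\tbinom{j+n-1}{n-1}\big((q-j)D^{n+1}+1\big)-\eta\sum_{j\le q/2}\tbinom{j+n-1}{n}\\
&=\frac{q^{n+1}}{(n+1)!}\big(D^{n+1}-2^{-n-1}\eta\big)+O(q^n).
\end{align*}
Together with \eqref{e:RR}, \eqref{e:top} and \eqref{e:lowerU}, this gives $k\sJ+c_n\Ent(\varphi)\le(1+C/k)\bar w$.
\end{proof}

From now on we also let a model $\cY$ of $X$ vary in a family, together with its morphism to $X\times \PP^1$. Constants which depend on that family are written $C_\cY$. The second bound has the sharp constant, at the price of an error involving the large weights.

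\begin{prop}\label{sharp}
Fix $\Lambda>0$ and an integer $\lambda\ge2\Lambda+1$. If $\bar w\le\Lambda k$, then
$$2\,\Ch(w)\ge\kappa_\cY(\varphi)-\bar S\,\frac{\bar w}{k}-\frac{C_\cY}{k^{n+1}}\sum_{w_j>\lambda k}w_j-C'k^{-1/2}.$$
Here $C'$ may depend on the families, $\Lambda$ and $\lambda$, while $C_\cY$ is independent of $\Lambda$ and $\lambda$.
\end{prop}

\begin{proof}
Take $\cX$ dominating both $\cY$ and the blow-up of $I$. Put
$$b=\lambda k,\qquad D=D_b,\qquad\tau=\sum_{\nu\ge b}g(\nu),\qquad\Theta=\sum_{w_j>b}w_j=\tau+b\,g(b).$$
We shall apply Proposition~\ref{twoterm} to $\cX\to\cY$ and $D$. As $D$ need not be nef, we first compare volumes with intersection numbers. Below, $s\ge0$ is rational and $q$ is a large divisible integer.

Write the integral closure of $I^q$ as $\bigoplus\fc_{q,\nu}t^\nu$. For $B$ ample on $X$,
$$\vol(D_b+sB)-(D_b+sB)^{n+1}=\lim_{q\to\infty}\frac{(n+1)!}{q^{n+1}}\sum_{\nu>qb}c\big(\fc_{q,\nu};q(A+sB)\big).$$
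Indeed, both sides vanish when $b\ge\max w_j$, and they change by the same amount when $b$ is lowered. By Lemma~\ref{colength}(a),
\begin{equation}\label{e:horizontal}
\vol(D+sB)-(D+sB)^{n+1}\ge\vol(D)-D^{n+1}\ge0.
\end{equation}
Proposition~\ref{entropy} gives $\sJ\le2\Lambda$, so $\vol(D)\ge D^{n+1}\ge k^{n+1}$ by \eqref{e:top}.

Next, let $\nu\ge0$ be an integer. Since $t^\nu\fa_\nu\subset I$, the spaces $t^iH^0(qP_{W_\nu})$, for $q\nu<i\le q(\nu+s)$, consist of sections of $q(D_\nu+sF)$. They are independent modulo $H^0(qD_\nu)$. By Lemma~\ref{colength}(c),
\begin{equation}\label{e:fibre}
\vol(D_\nu+sF)\ge\vol(D_\nu)+(n+1)s\big(k^nV-n!(1+C/k)g(\nu)\big).
\end{equation}
Taking $s=1$ and summing over $\nu\ge b$, until $D_\nu$ is nef, we find
\begin{equation}\label{e:tail}
\vol(D)-D^{n+1}\le(n+1)!\,(1+C/k)\,\tau.
\end{equation}

Lastly, let $Q$ be an effective vertical Cartier divisor. Choose $H'$ on $\cX$ with $H'$ and $H'+Q$ very ample. For $0\le i<qs$ we have $h^0(Q,qD-iQ)\le h^0(Q,q(D+sH'))$, and $D$ is nef on $Q$. Therefore
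\begin{equation}\label{e:vertical}
\vol(D-sQ)\ge\vol(D)-(n+1)s\,(D+sH')^n\cdot Q.
\end{equation}

Let $\gamma$ be as in \eqref{e:support}, and put $\delta(B)=\gamma(B)-D^n\cdot B$. For any class $B$ we have $\vol(D+sB)\le\vol(D)+(n+1)s\gamma(B)+O(s^2)$. Letting $s\to0$ in \eqref{e:horizontal}, \eqref{e:fibre} and \eqref{e:vertical} gives
$$\delta(B)\ge0\ \text{ for $B$ ample on $X$},\qquad\delta(F)\ge-Cg(b),\qquad\delta(Q)\le0.$$
In particular $\delta(F)=\delta(\cX_0)\le0$. Also $\delta(D)\le C\tau$, by \eqref{e:tail}. Since $A=D+(A-k\cL)-bF$, it follows that $0\le\delta(L)\le C\Theta/k$. Now $K_\cY=K_X+K_{\cY/X\times\PP^1}-2F$, where $K_X+CL$ is ample and $C_\cY\cX_0-K_{\cY/X\times\PP^1}$ is effective. As $g(b)\le\Theta/k$, we get
\begin{equation}\label{e:canonical}
\gamma(K_\cY)\ge D^n\cdot K_\cY-C_\cY\Theta/k=k^nV\big(\kappa_\cY(\varphi)-\lambda\bar S-2\big)-C_\cY\Theta/k.
\end{equation}
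Furthermore, $\gamma(F)\le k^nV$, and $\gamma(L)\le(A+bF)^n\cdot L+C\Theta/k\le C'k^n$. Because $L+F$ is big on $\cY$, the value of $\gamma$ on a fixed very ample divisor of $\cY$ is at most $C'k^n$. Thus Proposition~\ref{twoterm} applies, with $d=n+1$.

The sections $t^\nu s_j$, $w_j\le\nu\le b$, show that $h^0(D)\ge N(b+1-\bar w)+\tau-g(b)$. We insert this, \eqref{e:top}, \eqref{e:tail} and \eqref{e:canonical} in Proposition~\ref{twoterm}. The two terms $\tau$ cancel, and division by $k^nV/n!$ leaves
$$\frac{n!\,N}{k^nV}(b+1-\bar w)\le b-k\sJ-\frac{\kappa_\cY(\varphi)}2+\frac{\lambda\bar S}2+1+\frac{C_\cY\Theta}{k^{n+1}}+C'k^{-1/2}.$$
By \eqref{e:RR}, the left side is at least $b+1-\bar w+\frac12\bar S(\lambda-\bar w/k)-C'/k$. The proposition follows.
\end{proof}

We now show that if the Chow weight is bounded above, then $\varphi$ is close to a test configuration whose complexity does not depend on $k$.

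\begin{prop}\label{approx}
Fix $\Lambda>0$. For every $m\ge1$ there is an integer $\lambda_m$ with the following property. Suppose that $\bar w\le\Lambda k$, that $\Ch(w)\le\Lambda$, and that $k$ is large in terms of $m$ and $\Lambda$. Then there is $\psi\in\cH^T$, defined by a weighted basis of level $m+m_0$ with integer weights in $[0,m\lambda_m]$, such that $\max(\varphi,-\lambda_m)\le\psi\le0$ and
$$\int(\psi-\varphi)\MA(\varphi)\le\frac Cm,\qquad|\kappa_\cY(\psi)-\kappa_\cY(\varphi)|\le\frac{C_\cY}{\sqrt m}.$$
The function $\psi$ does not depend on $\cY$. The constants $C$ and $C_\cY$ depend on $\Lambda$, but not on $m$.
\end{prop}

\begin{proof}
We use the properties of multiplier ideals in \cite[Chapter~9]{Laz}. Let $\fb=\cJ(I^{m/k})$ on $X\times\C$. This ideal is $T\times\C^*$-invariant. By Nadel vanishing and Castelnuovo--Mumford regularity, $\fb\otimes\cO((m+m_0)L)$ is globally generated. So $\psi=(m+m_0)^{-1}\log|\fb|$ is defined by a weighted basis of level $m+m_0$ with non-negative integer weights. Subadditivity gives $I^m\subset\fb^k$. Together with the definition of $\fb$, this shows that on divisorial valuations
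$$m\varphi\le(m+m_0)\psi\le m\varphi+A_X+1.$$
Hence $\varphi\le\psi\le0$ and $m(\psi-\varphi)\le-m_0\varphi+A_X+1$. Proposition~\ref{entropy} bounds $\Ent(\varphi)$ and $\sJ$. The first estimate now follows from \eqref{e:standard}, and so does $\sE(\psi)-\sE(\varphi)\le C/m$.

To bound the weights, let $r=\lfloor k/(2m\,L\cdot H^{n-1})\rfloor$. Since $g(\lambda k)\le\Lambda N/\lambda$ for all $\lambda>0$, we can choose $\lambda_m$, independent of $k$, with $g(\lambda_mk)<h^0(rL)$. By Lemma~\ref{colength}(a), $c(\fa_{\lambda_mk};rL)\le g(\lambda_mk)$, so there is a non-zero section $u$ of $\fa_{\lambda_mk}(rL)$. Its multiplicity at each point is at most $rL\cdot H^{n-1}<k/m$, which makes $\cJ(u^{m/k})$ trivial. As $t^{\lambda_mk}u\in I$, we obtain $t^{m\lambda_m}\in\fb$. Thus the weights are at most $m\lambda_m$, and $\psi\ge-\lambda_m$.

For the last estimate, put $\cL'=\cL+\cL_\psi$ and $Q=\cL_\psi-\cL$, which is effective and vertical. Fix a relatively ample $\Q$-divisor $B=2L+U_0$ on $\cY$, with $U_0$ vertical. The divisors $C_\cY B\pm K_{\cY/\PP^1}$ are relatively ample, and $\cL_\psi^n-\cL^n=Q\cdot\sum_i\cL_\psi^i\cL^{n-1-i}$. Hence
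$$|\kappa_\cY(\psi)-\kappa_\cY(\varphi)|\le C_\cY\,B\cdot Q\cdot\cL'^{\,n-1}.$$
Similarly, $Q\cdot\cL'^{\,n}\le C(\sE(\psi)-\sE(\varphi))\le C/m$. By the Hodge index theorem, $\|U\|^2=-U^2\cdot\cL'^{\,n-1}$ defines a seminorm on vertical divisors. Write $B=\cL'+U_0+U_1$, where $U_1=2L-\cL'$ is effective. Then
$$\|Q\|^2\le Q\cdot\cL'^{\,n}\le C/m,\qquad \|U_1\|^2\le U_1\cdot\cL'^{\,n}\le C,$$
the latter by \eqref{e:standard} applied to $(\varphi+\psi)/2$. Also $\|U_0\|^2=U_0\cdot(2L-B)\cdot\cL'^{\,n-1}\le C_\cY$, because $\pm U_0\le C_\cY\cY_0$. The Cauchy--Schwarz inequality gives $B\cdot Q\cdot\cL'^{\,n-1}\le C_\cY/\sqrt m$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and \ref{uniform}}\label{s:proof}
By Matsusaka's big theorem, the polarized manifolds with Hilbert polynomial $P$ are fibres of finitely many families. In a family, a maximal torus of the geometric generic fibre, with a lift to the line bundle, spreads out over an \'etale cover of a dense open subset of the base. After shrinking, it is maximal in every fibre, since the reductive rank of a smooth affine group scheme is generically constant. By Noetherian induction, it is enough to treat a single family over an irreducible affine variety $S$, on which a fixed torus $T$ acts as a maximal torus of each fibre. For large $k$ the characters $\alpha_j$ and the form $\Fut_k$ are then the same on all fibres.

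Let $X_i$ be the fibres over a sequence of points of $S$. Fix a non-principal ultrafilter on $\mathbb N$; limits in $i$, and the words `almost all $i$', will refer to it. The corresponding ultrapower $\Omega$ of $\C$ is an algebraically closed extension of $\C$. Our sequence defines an $\Omega$-point of $S$, with fibre $X_\infty$. As an abstract field $\Omega$ is isomorphic to $\C$, so Section~\ref{s:review} applies to $X_\infty$.

Any finite collection of sections, test configurations and models of $X_\infty$ is defined over a finitely generated $\C[S]$-subalgebra $\Omega_0\subset\Omega$. Since $\Omega_0$ is finitely presented, its inclusion in $\Omega$ is induced by homomorphisms $\Omega_0\to\C$, defined for almost all $i$. These {\it specialize} the collection to the $X_i$. We may invert any non-zero element of $\Omega_0$, so generic flatness and generic smoothness are available. Thus a model $\cY$ specializes to models $\cY_i$ which lie in one family, and intersection numbers are preserved.

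Moreover, if $\psi\in\cH^T(X_\infty)$ specializes to $\psi_i$, then the pairs $(\alpha_j,w_j^{\psi_i})$ and $(\alpha_j,w_j^{\psi})$ agree at all levels $k$ beyond a bound independent of $i$. To see this, make the base change used for \eqref{e:limits}. The pairs are then the characters of $T\times\C^*$ on the sections of $\cO(k\cL_\psi)$ over the central fibre of the ample model. Up to powers of an ample line bundle there are finitely many of these sheaves, so generic flatness and Serre vanishing apply.

\begin{prop}\label{limit}
For every sequence $k_i\to\infty$, we have $\lim_i\sigma_{k_i}(X_i)=\sigma(X_\infty)$.
\end{prop}

\begin{proof}
Let $\psi\in\cH^T(X_\infty)$ with $\sJ_T(\psi)>0$, and take $w=w^{\psi_i}$ at level $k_i$. Since $\varphi_w\le\psi_i$, formula \eqref{e:mumford} gives $\Ch(w)\le\bar w+k_i\sE(\psi)$. By \eqref{e:limits}, $\lim\sigma_{k_i}(X_i)\le\sM_T(\psi)/\sJ_T(\psi)$. Hence $\lim\sigma_{k_i}(X_i)\le\sigma(X_\infty)$.

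For the reverse inequality, fix real numbers $\rho>\lim\sigma_{k_i}(X_i)$ and $\ell>0$. Constants may now depend on $\rho$ and $\ell$. For almost all $i$ there is a weighted basis $w$ of level $k_i$ on $X_i$ with $w^\perp\ne0$ and $2\,\Ch_T(w)\le\rho\|w\|_T$. After scaling $w$ and adding an affine function of the characters, we have $\min w_j=0$ and $\bar w/k_i=\|w\|_T=\ell$. Let $w^i$ be obtained by rounding the weights up to integers. This does not decrease $e(w)$, so it raises $\Ch$ by at most $1$. In view of \eqref{e:xi},
\begin{equation}\label{e:normal}
\lim\overline{w^i}/k_i=\lim\|w^i\|_T=\ell,\qquad\lim2\,\Ch_T(w^i)\le\rho\ell+2,\qquad\Ch(w^i)\le C.
\end{equation}
Put $\varphi_i=\varphi_{w^i}$. Proposition~\ref{entropy} shows that $\Ch(w^i)\ge-C$, so $\lim\sE(\varphi_i)=-\ell$ by \eqref{e:mumford}.

\smallskip
{\it The limit potential.} Let $\psi_{i,m}$ be the approximation of $\varphi_i$ given by Proposition~\ref{approx}. For fixed $m$, the weights and characters of its defining basis lie in a finite set, so they are the same for almost all $i$. The bases themselves define a basis of $H^0(X_\infty,(m+m_0)L)$. We obtain $\psi_m\in\cH^T(X_\infty)$ which specializes to $\psi_{i,m}$, with
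\begin{equation}\label{e:energy}
\sup\psi_m=0,\qquad-\ell\le\sE(\psi_m)\le-\ell+C/m.
\end{equation}
By \eqref{e:standard} and Proposition~\ref{approx},
$$\sE(\max(\psi_{i,m},\psi_{i,m'}))-\sE(\varphi_i)\le C/m+C/m'.$$
So $\psi_m$ and $\psi_{m'}$ are both at $d_1$-distance at most $C/m+C/m'$ from their maximum. Thus $(\psi_m)$ is a Cauchy sequence. Its limit $\varphi\in\cE^{1,T}(X_\infty)$ has $\sJ(\varphi)=-\sE(\varphi)=\ell$.

\smallskip
{\it Comparison of the weights.} Fix $m$, and let $v^i=w^{\psi_{i,m}}$ at level $k_i$. In an eigenbasis adapted to both filtrations, $0\le v^i_j\le\min(w^i_j,\lambda_mk_i)$. By \eqref{e:limits}, \eqref{e:normal} and \eqref{e:energy},
\begin{equation}\label{e:close}
\lim\,(\overline{w^i}-\overline{v^i})/k_i=\ell+\sE(\psi_m)\le C/m.
\end{equation}
This has three consequences. First, $|\lim\xi(w^i)-\xi(\psi_m)|\le C/m$, by \eqref{e:xi}. Second, $v^i\le w^i$ implies $\|v^i\|_T\ge\|w^i\|_T-(\overline{w^i}-\overline{v^i})/k_i$, whence $\sJ_T(\psi_m)\ge\ell-C/m$. Since $\sJ_T\le\sJ$, it follows that $\sJ_T(\varphi)=\ell$. Third, if $\lambda\ge2\lambda_m$, then $w^i_j\le2(w^i_j-v^i_j)$ whenever $w^i_j>\lambda k_i$, so that
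$$\lim\,k_i^{-n-1}\sum_{w^i_j>\lambda k_i}w^i_j\le C/m.$$

\smallskip
{\it The K-energy of the limit.} Let $\cY$ be any model of $X_\infty$. Keeping $m$ fixed, apply Proposition~\ref{sharp} to $w^i$ and $\cY_i$, with a fixed large $\lambda\ge2\lambda_m$. The term $C'k_i^{-1/2}$ disappears in the limit. By Proposition~\ref{approx}, \eqref{e:normal} and the consequences of \eqref{e:close},
$$\rho\ell+2\ge\kappa_\cY(\psi_m)-\bar S\ell-\Fut(\xi(\psi_m))-C_\cY/\sqrt m,$$
with $C_\cY$ independent of $m$. Let $m\to\infty$, and then take the supremum over $\cY$. By \eqref{e:sup} we get $\sM_T(\varphi)\le\rho\ell+2$. Theorem~\ref{ytd}(a) now gives $\sigma(X_\infty)\le\rho+2/\ell$. Since $\ell>0$ and $\rho>\lim\sigma_{k_i}(X_i)$ were arbitrary, the proof is complete.
\end{proof}

\noindent{\it Proof of Theorem~\ref{uniform}.} For a constant sequence $X_i=X$, we have $X_\infty=X\otimes\Omega$. Extension of scalars and specialization show that $\sigma(X_\infty)=\sigma(X)$. As the sequence $k_i$ in Proposition~\ref{limit} is arbitrary, $\sigma_k(X)\to\sigma(X)$.

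If the convergence were not uniform on $S$, there would be $\eta>0$, fibres $X_i$ and $k_i\to\infty$ with $|\sigma_{k_i}(X_i)-\sigma(X_i)|\ge2\eta$. Choose $k_i'\ge k_i$ with $|\sigma_{k'_i}(X_i)-\sigma(X_i)|\le\eta$. By Proposition~\ref{limit}, both $\sigma_{k_i}(X_i)$ and $\sigma_{k_i'}(X_i)$ have the finite limit $\sigma(X_\infty)$, which is a contradiction. $\Box$

\medskip
\noindent{\it Proof of Theorem~\ref{main} and Corollary~\ref{locus}.} We first check that $\sigma_k$ is lower semicontinuous for the Zariski topology of $S$. In a given eigenbasis, the function $w\mapsto\Ch_T(w)/\|w\|_T$ attains its minimum, and it depends only on the set of monomials occurring in the Chow form. There are finitely many such sets. Hence one finite list of weight vectors suffices to compute $\sigma_k$ on all fibres. For each $w$ in the list, $e(w)$ is an upper semicontinuous function on the bundle of $T$-invariant flags of the corresponding type. This bundle is projective over $S$, so the fibrewise maximum of $e(w)$ is upper semicontinuous on $S$, as required.

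By Theorem~\ref{uniform}, $\sigma$ is a uniform limit of lower semicontinuous functions, and so is lower semicontinuous. By Theorem~\ref{ytd}(b), the extremal locus is the open set $\{\sigma>0\}$. Corollary~\ref{locus} follows from this, the stratification described at the start of the section, and Chevalley's theorem.

Since $S$ is Noetherian, the increasing sequence of open sets $\{\sigma>1/j\}$ is eventually constant. There is therefore $\varepsilon>0$ such that $\sigma>0$ implies $\sigma\ge2\varepsilon$, in each of our finitely many families. Choose $k_0$ with $|\sigma_k-\sigma|<\varepsilon$ on all fibres, for all $k\ge k_0$. If (i) holds, then $\sigma\ge2\varepsilon$, which gives (ii). Clearly (ii) implies (iii). If (iii) holds, then $\sigma>0$, which gives (i). The last assertion of Theorem~\ref{main} is the Hilbert--Mumford criterion recalled after Definition~\ref{d:sigma}. $\Box$

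\begin{rem}
The estimates of Sections~\ref{s:frobenius} and \ref{s:weight} are algebraic and do not use Theorem~\ref{ytd}; K\"ahler metrics enter only through part (b) of that theorem. The ultrapower and the Noetherian argument make $k_0$ and $\varepsilon$ ineffective, and we do not obtain explicit values for them.
\end{rem}

\end{document}
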